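\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,booktabs}
\usepackage[margin=1.2in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Om}{\Omega}\newcommand{\R}{\mathbb{R}}\newcommand{\Sp}{\mathbb{S}^1}
\newcommand{\eps}{\varepsilon}\newcommand{\Ak}{A'_{k,\eta}}
\newcommand{\kess}{\kappa_{\mathrm{ess}}}\newcommand{\gess}{\gamma_{\mathrm{ess}}}
\newcommand{\jx}{\langle x\rangle}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Div}{div}

\title[Coercivity of the combined-field operator]{Coercivity of the combined-field operator on convex obstacles, with the sharp corner constant}
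\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The combined-field operator, with wavenumber $k$ and coupling parameter $\eta$, is the standard boundary integral operator of sound-soft scattering. Betcke and Spence conjectured that for $\eta=k$ and nontrapping obstacles it is coercive in $L^2$, uniformly for large $k$. There are non-convex counterexamples, and proofs have been limited to smooth convex obstacles of positive curvature. We prove the conjecture for every bounded convex planar domain, in particular for every convex polygon. We also determine the constant: for $\eta\ge k$ it tends to $\sin^2(\omega_*/4)$ as $k\to\infty$, where $\omega_*$ is the smallest interior angle. A multiplier identity splits the quadratic form into a sum of squares and a term that vanishes along straight sides and is bounded at a corner by the sharp static constant. For polygons the bounds are explicit; on the unit square coercivity holds for all $k\ge3.7$. In three dimensions we prove the conjecture for all convex $C^3$ obstacles and disprove it for all sufficiently slender convex pyramids.
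\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
Throughout, $\Om\subset\R^d$, $d\in\{2,3\}$, is a bounded convex domain with boundary $\Gamma$ and outward unit normal $n$. We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the inner product and norm of complex $L^2$ spaces, and $\|\cdot\|$ also for operator norms. The outgoing fundamental solution of the Helmholtz equation is $\Phi_k(z):=\frac i4H^{(1)}_0(k|z|)$ for $d=2$ and $\Phi_k(z):=e^{ik|z|}/(4\pi|z|)$ for $d=3$. For $x\in\Gamma$ put
\[S_k\phi(x):=\int_\Gamma\Phi_k(x-y)\phi(y)\,ds(y),\qquad D_k'\phi(x):=\int_\Gamma n(x)\cdot\nabla\Phi_k(x-y)\,\phi(y)\,ds(y).\]
These operators are bounded on $L^2(\Gamma)$ \cite{CGLS}. For $k>0$ and $\eta\in\R$, the \emph{combined-field operator} and its \emph{coercivity constant} are
\begin{equation}\label{gamma}
\Ak:=\tfrac12I+D_k'-i\eta S_k,\qquad\gamma(k,\eta):=\inf_{0\ne\phi\in L^2(\Gamma)}\frac{|(\Ak\phi,\phi)|}{\|\phi\|^2}.
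\end{equation}
Scattering by the sound-soft obstacle $\Om$ leads to an equation $\Ak\phi=f$, and the customary choice at high frequency is $\eta=k$. The operator of the indirect formulation is the transpose of $\Ak$ and has the same constant $\gamma$. If $\gamma>0$, the Galerkin method is stable on every subspace. This matters for the oscillatory trial spaces of high-frequency boundary element methods \cite{CL,DGS,HLM}, whose dimension is far too small for arguments based on a fine mesh.

\subsection*{State of the art}
Dom\'inguez, Graham and Smyshlyaev \cite{DGS} proved by separation of variables that $\gamma(k,k)$ is bounded below for large $k$ on the circle and the sphere. Betcke and Spence \cite{BS} computed numerical ranges for planar obstacles, including convex polygons, and conjectured the same for all nontrapping domains \cite[Conj.~6.2]{BS}. In this generality the conjecture is false: there are \emph{non-convex counterexamples} by Chandler-Wilde, Spence, Gibbs and Smyshlyaev \cite[\S6.3.2]{CSGS} and by Chandler-Wilde and Spence \cite{CS}.

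For \emph{convex obstacles} the strongest result is that of Spence, Kamotski and Smyshlyaev \cite{SKS}. If $\Gamma$ is $C^3$, piecewise analytic and of strictly positive curvature, there is $\eta_0=\eta_0(\Om)$ such that $\gamma(k,\eta)\ge\frac12-o(1)$ for $\eta\ge\eta_0k$ and $k\to\infty$. The lack of a proof for other obstacles is recorded in \cite[Rem.~4.5]{GMS}. On star-shaped domains one can turn to the star-combined operator \cite{SCGS}, which is coercive but contains an additional tangential derivative. To our knowledge, uniform coercivity of $\Ak$ itself has not been proved for any polygon.

\subsection*{Contribution}
Our argument resembles, and borrows its terminology from, the strategy that Liu \cite{Liu} introduced for the inf-sup constant of the divergence. There an exact multiplier identity gives a non-compact quadratic form a new weight, which is zero along the sides and is bounded at the corners by the sharp corner constant; what is left is compact and is estimated separately. The identity in \cite{Liu} concerns holomorphic functions, so the Helmholtz equation needs a different one. We provide the following.
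\begin{enumerate}
\item A \emph{multiplier identity} on planar convex curves (Proposition~\ref{prop:id}), with a multiplier that depends on two points. All propagating waves combine into a sum of squares. The evanescent waves carry the weight $\frac12|n(x)-n(y)|$.
\item A \emph{sharp corner estimate} (Proposition~\ref{prop:corner}): at every wavenumber the evanescent contribution of a corner is no larger in norm than for $k=0$.
\item A \emph{convergence theorem} for all planar convex domains (Theorem~\ref{thm:main}), with \emph{explicit two-sided bounds} for polygons (Theorem~\ref{thm:poly}).
\item A positive and a negative result in \emph{three dimensions} (Theorems~\ref{thm:smooth} and~\ref{thm:pyr}).
\end{enumerate}
\emph{Results.} Let $\Om\subset\R^2$ be any bounded convex domain, and let $\omega_*\in(0,\pi]$ be its smallest interior angle. Then
\begin{equation}\label{eq:limit}
\lim_{k\to\infty}\gamma(k,\eta)=\sin^2\frac{\omega_*}4\qquad\text{uniformly in }\eta\ge k .
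\end{equation}
This proves the conjecture of Betcke and Spence for planar convex obstacles. For the unit square, $0.1464-0.535/k\le\gamma(k,\eta)\le0.1465$ whenever $\eta\ge k>0$. In $\R^3$ the limit is $\frac12$ for every convex $C^3$ domain, with no condition on the curvature. For sufficiently slender convex pyramids, on the other hand, $\gamma(k,\eta)=0$ for all $k$ and $\eta$.

\subsection*{Organisation}
Section~\ref{sec:curves} collects facts on convex curves and states the upper bound for $\gamma$. Section~\ref{sec:mult} contains the multiplier identity and Section~\ref{sec:corner} the corner estimate. Section~\ref{sec:conv} proves \eqref{eq:limit}, and Section~\ref{sec:poly} makes it explicit for polygons. Section~\ref{sec:3d} treats $d=3$, and Section~\ref{sec:app} the Galerkin method. The upper bound, which is essentially known, is proved in Appendix~\ref{app:lit}. Table~\ref{tab:notation} lists the planar notation.

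\begin{table}[ht]
\caption{Notation of Sections~\ref{sec:curves}--\ref{sec:poly}. Constants $c,C>0$ depend only on $\Om$.}\label{tab:notation}
\centering\small
\begin{tabular}{@{}lll@{}}
\toprule
Symbol & Meaning & Defined in\\
\midrule
$\nu$, $\ell(x,y)$ & curvature measure, distance along $\Gamma$ & Section~\ref{sec:curves}\\
$\omega_*$, $\kess$, $\gess$ & smallest opening, corner constants & \eqref{eq:kess}\\
$m$, $w$ & multiplier and weight & \eqref{eq:mw}\\
$a$, $b$ & components of $x-y$ across and along $w$ & \eqref{eq:ab}\\
$E_k$, $R_k$ & evanescent kernel, remainder & \eqref{eq:E}, \eqref{eq:R}\\
$K_{k,\alpha}$ & corner operator & \eqref{eq:K}\\
\bottomrule
\end{tabular}
\end{table}

\section{Convex curves and the corner bound}\label{sec:curves}
In Sections~\ref{sec:curves}--\ref{sec:poly}, $d=2$. For $p\in\Gamma$ let $\omega(p)\in(0,\pi]$ be the opening of the tangent cone of $\Om$ at $p$; we call $p$ a \emph{corner} if $\omega(p)<\pi$. The \emph{curvature measure} $\nu$ assigns to an open arc the angle through which $n$ turns along it. It has total mass $2\pi$, and $\nu(\{p\})=\pi-\omega(p)$. Hence there are at most countably many corners, and $\omega$ attains its minimum. The arguments $x,y$ of kernels on $\Gamma$ are always distinct and are not corners.

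\begin{definition}[corner constants]
We put
\begin{equation}\label{eq:kess}
\omega_*:=\min_{p\in\Gamma}\omega(p),\qquad\kess:=\cos\frac{\omega_*}2,\qquad\gess:=\frac{1-\kess}2=\sin^2\frac{\omega_*}4>0 .
\end{equation}
\end{definition}

Let $\ell(x,y)$ be the length of the shorter arc joining $x$ and $y$. Since $\Gamma$ is a Lipschitz curve and $\Om$ is convex,
\begin{equation}\label{eq:convex}
|x-y|\ge c\,\ell(x,y),\qquad n(x)\cdot(x-y)\ge0\ge n(y)\cdot(x-y).
\end{equation}
We shall often use Hilbert's inequality: the kernel $1/(s+t)$ has norm $\pi$ on $L^2(0,\infty)$.

\begin{lemma}[turning of the normal]\label{lem:turn}
Let $I$ be $\Gamma$ or an open arc of length at most $|\Gamma|/2$. The kernel $|n(x)-n(y)|/|x-y|$ defines an operator on $L^2(I)$ of norm at most $C\nu(I)$.
\end{lemma}
\begin{proof}
The shorter open arc $J$ joining $x,y\in I$ lies in $I$, and $|n(x)-n(y)|\le\nu(J)$. For $p\in J$ we have $\ell(x,y)=\ell(x,p)+\ell(y,p)$. By \eqref{eq:convex},
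\[\frac{|n(x)-n(y)|}{|x-y|}\le C\int_I\frac{d\nu(p)}{\ell(x,p)+\ell(y,p)} .\]
For fixed $p$, the curve $\Gamma$ consists of two arcs on which $\ell(\cdot,p)$ is an arclength parameter. So the integrand is a kernel of norm at most $2\pi$, by Hilbert's inequality.
\end{proof}

The vector $\nabla\Phi_k(z)$ is a multiple of $z$, and $\nabla\Phi_k(z)=-z/(2\pi|z|^2)+o(1)$ as $z\to0$. With \eqref{eq:convex} this gives, for a constant $C_k$ depending also on $k$,
\begin{equation}\label{eq:abs}
|n(x)\cdot\nabla\Phi_k(x-y)|\le C_k\frac{|n(x)-n(y)|}{|x-y|}.
\end{equation}
By Lemma~\ref{lem:turn}, $(D_k'\phi,\phi)$ is an absolutely convergent double integral for every $\phi\in L^2(\Gamma)$.

On a convex polygon, $\kess/2$ is the essential norm of the static double-layer operator on $L^2(\Gamma)$; see \cite{Shelepov} and the survey in \cite{CS}. The next lemma is the form of this fact that we need. Its proof is in Appendix~\ref{app:lit}.
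\begin{lemma}[corner bound]\label{lem:upper}
$\gamma(k,\eta)\le\gess$ for all $k>0$ and $\eta\in\R$.
\end{lemma}

\section{The multiplier identity}\label{sec:mult}
The function $\nabla\Re\Phi_k$ is real and odd. If a real vector $m(x,y)$ is symmetric in $x$ and $y$, the kernel $m(x,y)\cdot\nabla\Re\Phi_k(x-y)$ is therefore skew-symmetric. Thus, in the singular part of $\Re(D_k'\phi,\phi)$, we may replace $n(x)$ by $n(x)-m(x,y)$. We choose $m$ to make this difference small.

\begin{definition}[multiplier and weight]
For $x,y\in\Gamma$ let $z:=x-y$. The \emph{multiplier} and its \emph{weight} are
\begin{equation}\label{eq:mw}
m:=\tfrac12\big(n(x)+n(y)\big),\qquad w:=n(x)-m=\tfrac12\big(n(x)-n(y)\big).
\end{equation}
If $w\ne0$, we put, with $\perp$ denoting rotation by $\pi/2$,
\begin{equation}\label{eq:ab}
e:=w/|w|,\qquad a:=z\cdot e^\perp,\qquad b:=z\cdot e .
\end{equation}
\end{definition}
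Thus $m\cdot w=0$ and $|m|^2+|w|^2=1$, and $|w|$, $a$, $b$ are symmetric in $x$ and $y$. The weight vanishes if $x$ and $y$ lie on one straight side. If they lie on two straight sides that meet at the angle $\omega$, then $|w|=\cos(\omega/2)$.

\begin{lemma}[transversality]\label{lem:trans}
If $w\ne0$, then $b\ge c\,|x-y|$.
\end{lemma}
\begin{proof}
Choose the origin and $0<r<R$ such that $\{|x|<r\}\subset\Om\subset\{|x|<R\}$. By \eqref{eq:convex}, $(m+w)\cdot z\ge0\ge(m-w)\cdot z$, that is, $|m|\,|a|\le|w|\,b$. Hence $b\ge0$ and $|m|^2|z|^2\le(|w|^2+|m|^2)b^2=b^2$. This proves the claim, with $c=r/(2R)$, if $|m|\ge r/(2R)$. Otherwise we use $n(x)\cdot x\ge r$ and $n(y)\cdot y\ge r$:
\[b\ge w\cdot z=n(x)\cdot x+n(y)\cdot y-m\cdot(x+y)\ge2r-2R|m|\ge r\ge\frac r{2R}|z| .\qedhere\]
\end{proof}

\begin{definition}[evanescent kernel and remainder]
For $k\ge0$, $a\in\R$ and $b>0$ let
\begin{equation}\label{eq:E}
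E_k(a,b):=\frac1{2\pi}\int_{|\xi|>k}e^{i\xi a-\beta b}\,d\xi,\qquad\beta:=\sqrt{\xi^2-k^2}.
\end{equation}
The \emph{remainder} $R_k$ is the integral operator on $\Gamma$ with the kernel
\begin{equation}\label{eq:R}
R_k(x,y):=\tfrac12|w|\,E_k(a,b)\quad\text{if }w\ne0,\qquad R_k(x,y):=0\quad\text{if }w=0 .
\end{equation}
\end{definition}
The function $E_k$ is real and even in $a$, and $E_0(a,b)=b/(\pi(a^2+b^2))$ is the Poisson kernel.

\begin{lemma}[kernel bounds]\label{lem:E}
For $k>0$ and $b>0$,
\[|E_k(a,b)|\le\min\Big\{\frac1{\pi b},\frac1{\pi kb^2}\Big\},\qquad|\partial_aE_k(a,b)|\le\frac1{\pi b^2},\qquad|\partial_bE_k(a,b)|\le\frac1{\pi b^2}.\]
\end{lemma}
\begin{proof}
For $\xi>k$ we have $\xi\,d\xi=\beta\,d\beta$ and $\beta/\xi\le\min\{1,\beta/k\}$. Hence $|E_k|\le\frac1\pi\int_0^\infty\min\{1,\beta/k\}e^{-\beta b}d\beta$. Both derivatives are bounded by $\frac1\pi\int_k^\infty\xi e^{-\beta b}d\xi=\frac1\pi\int_0^\infty\beta e^{-\beta b}d\beta$.
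\end{proof}
Lemmas~\ref{lem:trans} and~\ref{lem:E} give, with $C$ independent of $k$,
\begin{equation}\label{eq:Rbound}
|R_k(x,y)|\le C\min\Big\{\frac{|n(x)-n(y)|}{|x-y|},\ \frac1{k|x-y|^2}\Big\}.
\end{equation}
In particular $R_k$ is bounded on $L^2(\Gamma)$, and it is self-adjoint.

The next proposition reduces coercivity to a bound for $R_k$.
\begin{proposition}[multiplier identity]\label{prop:id}
Let $\eta\ge k>0$ and $\phi\in L^2(\Gamma)$. For $\theta\in\Sp$ and $\lambda\in\R$ put
\[F(\theta,\lambda):=\int_{\{y\in\Gamma:\ \theta\cdot n(y)<\lambda\}}e^{-ik\theta\cdot y}\phi(y)\,ds(y).\]
Then
\begin{equation}\label{eq:id}
\Re(\Ak\phi,\phi)=\tfrac12\|\phi\|^2+\frac k{8\pi}\int_{\Sp}\int_{-1}^{\eta/k}|F(\theta,\lambda)|^2\,d\lambda\,d\theta-(R_k\phi,\phi).
\end{equation}
Consequently $\Re(\Ak\phi,\phi)\ge(\frac12-\|R_k\|)\|\phi\|^2$.
\end{proposition}
\begin{proof}
\emph{Step 1: the Hermitian part.} By \eqref{eq:abs} and Fubini's theorem,
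\[\Re(\Ak\phi,\phi)=\tfrac12\|\phi\|^2+\int_\Gamma\int_\Gamma H(x,y)\,\phi(y)\overline{\phi(x)}\,ds(y)\,ds(x),\]
where, because $\Phi_k$ is even and $\nabla\Phi_k$ is odd,
\begin{align*}
H(x,y)&=\tfrac12\big[n(x)\cdot\nabla\Phi_k(z)-n(y)\cdot\overline{\nabla\Phi_k(z)}\big]+\eta\Im\Phi_k(z)\\
&=w\cdot\nabla\Re\Phi_k(z)+i\,m\cdot\nabla\Im\Phi_k(z)+\eta\Im\Phi_k(z).
\end{align*}

\emph{Step 2: plane waves.} Since $\Im\Phi_k(z)=\frac14J_0(k|z|)=\frac1{8\pi}\int_{\Sp}e^{ik\theta\cdot z}d\theta$,
\begin{equation}\label{eq:im}
i\,m\cdot\nabla\Im\Phi_k(z)+\eta\Im\Phi_k(z)=\frac k{8\pi}\int_{\Sp}\Big(\frac\eta k-\theta\cdot m\Big)e^{ik\theta\cdot z}\,d\theta .
\end{equation}
Let $w\ne0$. Then $b>0$ by Lemma~\ref{lem:trans}, and we may use Sommerfeld's classical representation
\[\Phi_k(ae^\perp+be)=\frac i{4\pi}\int_\R\frac{e^{i\xi a+i\zeta b}}\zeta\,d\xi,\qquad\zeta:=\begin{cases}\sqrt{k^2-\xi^2},&|\xi|<k,\\ i\beta,&|\xi|>k.\end{cases}\]
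Differentiate it in $b$. For $|\xi|<k$ substitute $\xi e^\perp+\zeta e=k\theta$, so that $\theta\cdot e>0$ and $|d\xi|=k(\theta\cdot e)\,d\theta$. This gives
\[e\cdot\nabla\Phi_k(z)=-\frac k{4\pi}\int_{\theta\cdot e>0}(\theta\cdot e)\,e^{ik\theta\cdot z}\,d\theta-\tfrac12E_k(a,b).\]
Taking real parts, using the symmetry $\theta\mapsto-\theta$ and multiplying by $|w|$, we obtain
\begin{equation}\label{eq:re}
w\cdot\nabla\Re\Phi_k(z)=-\frac k{8\pi}\int_{\Sp}|\theta\cdot w|\,e^{ik\theta\cdot z}\,d\theta-R_k(x,y).
\end{equation}
This is also true for $w=0$.

\emph{Step 3: the sum of squares.} We have $\theta\cdot m+|\theta\cdot w|=\max\{\theta\cdot n(x),\theta\cdot n(y)\}$, and this number lies in $[-1,\eta/k]$. Therefore
\[\frac\eta k-\theta\cdot m-|\theta\cdot w|=\int_{-1}^{\eta/k}\mathbf 1_{\{\theta\cdot n(x)<\lambda\}}\,\mathbf 1_{\{\theta\cdot n(y)<\lambda\}}\,d\lambda .\]
Insert this into the sum of \eqref{eq:im} and \eqref{eq:re}, write $e^{ik\theta\cdot z}=e^{ik\theta\cdot x}e^{-ik\theta\cdot y}$, and integrate against $\phi(y)\overline{\phi(x)}$. The result is \eqref{eq:id}.
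\end{proof}

\begin{remark}
For points at distance of order one, the kernel of $D_k'$ is typically of size $k^{1/2}$, while that of $R_k$ is $O(k^{-1})$. The identity has moved the large oscillatory part of the operator into a nonnegative term.
\end{remark}

\section{The corner operator}\label{sec:corner}
Consider a straight corner of opening $2\alpha$, $0<\alpha\le\pi/2$, and the points $x=s(\cos\alpha,\sin\alpha)$ and $y=t(\cos\alpha,-\sin\alpha)$ on its two sides. Then $w=(0,\cos\alpha)$, and \eqref{eq:R} becomes
\begin{equation}\label{eq:K}
R_k(x,y)=\tfrac12\cos\alpha\;K_{k,\alpha}(s,t),\qquad K_{k,\alpha}(s,t):=E_k\big((s-t)\cos\alpha,\,(s+t)\sin\alpha\big).
\end{equation}
We call $K_{k,\alpha}$, acting on $L^2(0,\infty)$, the \emph{corner operator}. Lemma~\ref{lem:E} and Hilbert's inequality give $\|K_{k,\alpha}\|\le1/\sin\alpha$. This would suffice only for obtuse corners. We show that the norm is at most $1$.

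\begin{lemma}[static corner]\label{lem:static}
$\|K_{0,\alpha}\|=1$, and this is the supremum of $(K_{0,\alpha}g,g)$ over real $g\in C_c(0,\infty)$ with $\|g\|=1$.
\end{lemma}
\begin{proof}
The unitary map $g\mapsto\sqrt2\,e^\sigma g(e^{2\sigma})$ onto $L^2(\R)$ turns $K_{0,\alpha}$ into convolution with
\[\frac1\pi\,\frac{\sin\alpha\cosh\sigma}{\sinh^2\sigma+\sin^2\alpha}.\]
This function is positive and even, and its integral is $1$. Its Fourier transform is therefore real and continuous, has modulus at most $1$, and equals $1$ at the origin.
\end{proof}

\begin{proposition}[sharp corner estimate]\label{prop:corner}
$\|K_{k,\alpha}\|\le1$ for all $k>0$.
\end{proposition}
\begin{proof}
\emph{Step 1: duality.} For $k\ge0$ and $|\xi|>k$ put
\[\mu_k(\xi):=\sqrt{\xi^2-k^2}\,\sin\alpha+i\xi\cos\alpha,\qquad\mathcal L_kg(\xi):=\int_0^\infty e^{-t\mu_k(\xi)}g(t)\,dt .\]
By \eqref{eq:E}, $K_{k,\alpha}=\frac1{2\pi}\mathcal L_k^*\mathcal L_k$. An operator and its transpose have the same norm. Hence $\|K_{k,\alpha}\|\le1$ if and only if
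\begin{equation}\label{eq:Q}
Q_k(h):=\int_0^\infty\Big|\int h(\xi)e^{-t\mu_k(\xi)}d\xi\Big|^2dt=\iint\frac{h(\xi)\overline{h(\xi')}}{\mu_k(\xi)+\overline{\mu_k(\xi')}}\,d\xi\,d\xi'\le2\pi\|h\|^2
\end{equation}
for all continuous $h$ with compact support in $\{|\xi|>k\}$. For $k=0$ this holds by Lemma~\ref{lem:static}.

\emph{Step 2: the Joukowski substitution.} Let $k>0$, and substitute $\xi=\frac k2(r+r^{-1})$ with $r\in\R$, $|r|>1$. Then $d\xi=\frac k2(1-r^{-2})\,dr$ and $\sqrt{\xi^2-k^2}=\frac k2(|r|-|r|^{-1})$. The number $\tau:=\mu_0(r)$ has modulus $|r|$, and $\mu_k(\xi)=\frac k2(\tau-\tau^{-1})$. With $\tau':=\mu_0(r')$,
\[\frac1{\mu_k(\xi)+\overline{\mu_k(\xi')}}=\frac2k\,\frac1{(\tau+\overline{\tau'})\big(1-(\tau\overline{\tau'})^{-1}\big)}=\frac2k\sum_{j=0}^\infty\frac{\tau^{-j}\,\overline{\tau'}^{\,-j}}{\tau+\overline{\tau'}} .\]
The series converges uniformly on the support of the integrand in \eqref{eq:Q}.

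\emph{Step 3: summation.} Put $h_j(r):=\frac k2(1-r^{-2})\,\tau^{-j}h(\xi(r))$ for $|r|>1$, and $h_j(r):=0$ otherwise. By Step~2 and \eqref{eq:Q} for $k=0$,
\begin{align*}
Q_k(h)=\frac2k\sum_{j=0}^\infty Q_0(h_j)&\le\pi k\int_{|r|>1}(1-r^{-2})^2\sum_{j=0}^\infty r^{-2j}\,|h(\xi(r))|^2\,dr\\
&=\pi k\int_{|r|>1}(1-r^{-2})\,|h(\xi(r))|^2\,dr=2\pi\|h\|^2 .\qedhere
\end{align*}
\end{proof}

\section{Convergence of the coercivity constant}\label{sec:conv}
\begin{theorem}[planar convex obstacles]\label{thm:main}
Let $\Om\subset\R^2$ be a bounded convex domain. For every $\delta>0$ there is $k_0=k_0(\Om,\delta)$ such that, for all $\eta\ge k\ge k_0$,
\[\Re(\Ak\phi,\phi)\ge(\gess-\delta)\|\phi\|^2\qquad(\phi\in L^2(\Gamma)).\]
Hence $\gess-\delta\le\gamma(k,\eta)\le\gess$ for these $k$ and $\eta$, and \eqref{eq:limit} holds.
\end{theorem}
\begin{proof}
By Proposition~\ref{prop:id} and Lemma~\ref{lem:upper} it suffices to prove
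\begin{equation}\label{eq:goal}
\limsup_{k\to\infty}\|R_k\|\le\tfrac12\kess .
\end{equation}

\emph{Step 0: partition.} Let $\eps>0$. Since $\nu$ is finite, there are finitely many points $p_1,\dots,p_M$ that divide $\Gamma$ into open arcs $I_1,\dots,I_M$ with $\nu(I_j)\le\eps$ and $|I_j|\le|\Gamma|/4$. Halve every arc, and let $\Gamma_j^-$ and $\Gamma_j^+$ be the two half-arcs that end at $p_j$. Split the kernel as $R_k=R^{\rm s}+R^{\rm c}+R^{\rm f}$. The \emph{side part} $R^{\rm s}$ is its restriction to $\bigcup_jI_j\times I_j$. The \emph{corner part} $R^{\rm c}$ is its restriction to $\bigcup_j(\Gamma_j^+\times\Gamma_j^-)\cup(\Gamma_j^-\times\Gamma_j^+)$. The \emph{far part} $R^{\rm f}$ is the rest. The constants $c,C$ below do not depend on $\eps$, $j$ or $k$.

\emph{Step 1: the side part.} The operator $R^{\rm s}$ is block diagonal. By \eqref{eq:Rbound} and Lemma~\ref{lem:turn}, $\|R^{\rm s}\|\le C\eps$.

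\emph{Step 2: the corner part.} Fix $j$ and put $\alpha:=\omega(p_j)/2$. Let $x\in\Gamma_j^+$ and $y\in\Gamma_j^-$ be at arclength $s$ and $t$ from $p_j$. A superscript $0$ marks the quantities belonging to the points at distances $s$ and $t$ from $p_j$ on the two sides of the tangent cone. Thus $R_k^0=\frac12\cos\alpha\,K_{k,\alpha}(s,t)$ by \eqref{eq:K}. Along each half-arc the tangent turns by at most $\eps$, so
\[|z-z^0|\le\eps(s+t),\qquad|w-w^0|\le\eps .\]
By Lemma~\ref{lem:trans} and \eqref{eq:convex}, $b\ge c(s+t)$ if $w\ne0$. Likewise $b^0=(s+t)\sin\alpha\ge c(s+t)$ if $w^0\ne0$, since $2\alpha\ge\omega_*$. We claim that
\begin{equation}\label{eq:compare}
|R_k(x,y)-R_k^0|\le\frac{C\eps}{s+t}.
\end{equation}
If $w=0$ or $w^0=0$, then $|w|,|w^0|\le\eps$, and Lemma~\ref{lem:E} bounds the two terms separately. Otherwise $|e-e^0|\le2\eps/|w^0|$, so that $|a-a^0|$ and $|b-b^0|$ are at most $3\eps(s+t)/|w^0|$. Now \eqref{eq:compare} follows from
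\[2|R_k(x,y)-R_k^0|\le|w-w^0|\,|E_k(a,b)|+|w^0|\,|E_k(a,b)-E_k(a^0,b^0)|,\]
the mean value theorem and Lemma~\ref{lem:E}.

By \eqref{eq:compare}, Hilbert's inequality and Proposition~\ref{prop:corner}, the block $B_j\colon L^2(\Gamma_j^-)\to L^2(\Gamma_j^+)$ of $R_k$ has norm at most $\frac12\cos\alpha+C\eps\le\frac12\kess+C\eps$. The operator $R^{\rm c}$ is the orthogonal sum of the operators $\left(\begin{smallmatrix}0&B_j\\B_j^*&0\end{smallmatrix}\right)$. Hence $\|R^{\rm c}\|\le\frac12\kess+C\eps$.

\emph{Step 3: the far part.} Where $R^{\rm f}\ne0$ we have $\ell(x,y)\ge\frac12\min_j|I_j|$. By \eqref{eq:convex} and \eqref{eq:Rbound}, $\|R^{\rm f}\|=O(1/k)$ for the fixed partition.

Altogether $\limsup_k\|R_k\|\le\frac12\kess+C\eps$. Since $\eps$ was arbitrary, \eqref{eq:goal} follows.
\end{proof}

\section{Explicit bounds for polygons}\label{sec:poly}
Let $\Om$ be a convex polygon, and let $\Gamma_j$ be the union of the two half-sides that end at its $j$-th vertex. Put
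\begin{equation}\label{eq:COm}
C_\Om:=\frac1{2\pi}\max_j\sup_{x\in\Gamma_j}\int_{\Gamma\setminus\Gamma_j}\frac{|w|}{b^2}\,ds(y),
\end{equation}
where the integrand is $0$ if $w=0$. The points $x,y$ that contribute lie on different sides and in different sets $\Gamma_j$. Their distance is therefore bounded below, and $C_\Om<\infty$ by Lemma~\ref{lem:trans}.

\begin{theorem}[two-sided bounds]\label{thm:poly}
For every convex polygon and all $\eta\ge k>0$,
\[\gess-\frac{C_\Om}k\le\gamma(k,\eta)\le\gess .\]
\end{theorem}
\begin{proof}
Split $R_k$ as in the proof of Theorem~\ref{thm:main}, with the sides as the arcs $I_j$. Then $R^{\rm s}=0$, and $\|R^{\rm c}\|\le\frac12\kess$ by \eqref{eq:K} and Proposition~\ref{prop:corner}. The kernel $R^{\rm f}$ is symmetric and bounded by $|w|/(2\pi kb^2)$, by Lemma~\ref{lem:E}. Schur's test gives $\|R^{\rm f}\|\le C_\Om/k$. Now apply Proposition~\ref{prop:id} and Lemma~\ref{lem:upper}.
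\end{proof}

\emph{Square and equilateral triangle.} Let the sides have length $1$ and the angles be $2\alpha$, and let $x$ be at distance $s\le\frac12$ from the nearest vertex. The two sides adjacent to the side of $x$ contribute to the integral in \eqref{eq:COm} the amount
\[\frac{\cos\alpha}{\sin^2\alpha}\Big(\int_{1/2}^1\frac{dt}{(s+t)^2}+\int_0^1\frac{dt}{(1-s+t)^2}\Big).\]
The bracket is convex in $s$, with the values $\frac32$ at $s=0$ and $\frac53$ at $s=\frac12$. On the square, the opposite side has $|w|=b=1$ and contributes $1$. This gives Table~\ref{tab:poly}.

\begin{table}[ht]
\caption{The constants of Theorem~\ref{thm:poly} for unit side length.}\label{tab:poly}
\centering\small\renewcommand{\arraystretch}{1.4}
\begin{tabular}{llll}
\toprule
domain & $\gess$ & $C_\Om$ & coercive for\\
\midrule
square & $\sin^2\frac\pi8=0.1464\ldots$ & $\frac{3+5\sqrt2}{6\pi}<0.535$ & $\eta\ge k\ge3.7$\\
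equilateral triangle & $\sin^2\frac\pi{12}=0.0669\ldots$ & $\frac5{\sqrt3\,\pi}<0.919$ & $\eta\ge k\ge13.8$\\
\bottomrule
\end{tabular}
\end{table}

\section{Three dimensions}\label{sec:3d}
In this section $d=3$, $\jx:=(1+|x|^2)^{1/2}$ and $\hat x:=x/|x|$.

\subsection{Smooth convex obstacles}
\begin{theorem}\label{thm:smooth}
Let $\Om\subset\R^3$ be a bounded convex domain of class $C^3$. For $\eta\ge k\ge2$,
\[\Re(\Ak\phi,\phi)\ge\big(\tfrac12-Ck^{-1/6}\log k\big)\|\phi\|^2\qquad(\phi\in L^2(\Gamma)).\]
Moreover $\gamma(k,\eta)\to\frac12$ as $k\to\infty$, uniformly in $\eta\ge k$.
\end{theorem}
Here the multiplier is a vector field on $\R^3$ that equals $n$ on $\Gamma$, and we insert it into the identity of Morawetz \cite{Morawetz}. This idea is due to \cite{SKS}, where strict monotonicity of the field absorbs the lower-order terms. We bound those terms directly, which allows a field that is merely monotone and has length close to $1$ at infinity. We use two published estimates, both for $k\ge2$. By Galkowski and Smith \cite{GS}, on a compact $C^{1,1}$ surface,
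\begin{equation}\label{eq:GS}
\|S_k\|+\|S_{k+i}\|\le C\sigma_k,\qquad\sigma_k:=k^{-1/2}\log k .
\end{equation}
By the free resolvent estimate of Agmon \cite[App.~A]{Agmon}, $v:=\Phi_k*f$ satisfies
\begin{equation}\label{eq:Agmon}
k\|\jx^{-1}v\|_{L^2(\R^3)}+\|\jx^{-1}\nabla v\|_{L^2(\R^3)}\le C\|\jx f\|_{L^2(\R^3)} .
\end{equation}

\begin{lemma}[single-layer potential]\label{lem:pot}
For $k\ge2$, the potential $u(x):=\int_\Gamma\Phi_k(x-y)\phi(y)\,ds(y)$ satisfies
\[k\|\jx^{-1}u\|_{L^2(\R^3)}+\|\jx^{-1}\nabla u\|_{L^2(\R^3)}\le C(k\sigma_k)^{1/2}\|\phi\| .\]
\end{lemma}
\begin{proof}
Let $u_1\in H^1(\R^3)$ be the same potential with wavenumber $k+i$. Then $\|\nabla u_1\|^2-(k+i)^2\|u_1\|^2=(\phi,S_{k+i}\phi)$. The imaginary part and \eqref{eq:GS} give $k\|u_1\|^2\le C\sigma_k\|\phi\|^2$, and then the real part gives $\|\nabla u_1\|^2\le Ck\sigma_k\|\phi\|^2$. Fix $\chi\in C_c^\infty(\R^3)$ with $\chi=1$ near $\overline\Om$. The function $\chi u_1$ obeys the asserted bound. The difference $u-\chi u_1$ is outgoing and equals $\Phi_k*f$, with
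\[f:=(1-2ik)\chi u_1+2\nabla\chi\cdot\nabla u_1+(\Delta\chi)u_1 .\]
Since $\|\jx f\|\le C(k\sigma_k)^{1/2}\|\phi\|$, the claim follows from \eqref{eq:Agmon}.
\end{proof}

\begin{lemma}[existence of a multiplier]\label{lem:psi}
For $0<\eps\le\frac12$ there is a convex $\psi\in C^3(\R^3)$ such that $\nabla\psi=n$ on $\Gamma$,
\[|\nabla\psi|\le C,\qquad|\nabla^2\psi|\le C\jx^{-1},\qquad|\nabla^3\psi|\le C\eps^{-1}\jx^{-2}\]
with $C$ independent of $\eps$, and $\hat x\cdot\nabla\psi(x)$ tends uniformly to a constant $\Lambda\le1+\eps^2$ as $|x|\to\infty$.
\end{lemma}
\begin{proof}
The signed distance $\rho$ to $\Gamma$, negative in $\Om$, is convex. It is $C^3$ on $\{\rho>-2\delta\}$ for some $\delta>0$. Outside $\overline\Om$ we have $0\le\nabla^2\rho\le\rho^{-1}I$, and $\nabla\rho(x)-\hat x\to0$ as $|x|\to\infty$. Let $g$ be smooth, convex and nondecreasing, constant on $(-\infty,-\delta]$, and with $g(t)=t$ for $t\ge0$. Then $\psi_0:=g\circ\rho\in C^3(\R^3)$ is convex, and $\nabla\psi_0=n$ on $\Gamma$.

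Let $\varphi\ge0$ be a radial mollifier supported in the unit ball. Let $q\ge0$ be smooth, convex and radial, zero near $\overline\Om$, and equal to $|x|$ minus a positive constant for large $|x|$. Put
\[U(x,s):=\int\psi_0(x+sy)\varphi(y)\,dy,\qquad\psi(x):=U(x,\eps q(x)).\]
The function $U$ is convex on $\R^4$ and even in $s$, hence nondecreasing in $s\ge0$. So $\psi$ is convex. It equals $\psi_0$ near $\overline\Om$, and on bounded sets its $C^3$ norm is bounded uniformly in $\eps$.

For large $|x|$, the number $s=\eps q(x)$ lies between $\eps|x|/2$ and $|x|/2$. There the first derivatives of $U$ are bounded and the second are $O(|x|^{-1})$. The third are $O(s^{-1}|x|^{-1})$, as one sees by putting one derivative on the mollifier. Since $|\nabla^jq|\le C|x|^{1-j}$, the chain rule gives the stated bounds. Finally $\hat x\cdot\nabla\psi(x)$ tends to $\Lambda:=\int|\hat x+\eps y|\varphi(y)\,dy$, which does not depend on $\hat x$. By the Cauchy--Schwarz inequality, $\Lambda\le(1+\eps^2)^{1/2}$.
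\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
By density we may take $\phi$ H\"older continuous. Then its potential $u$ is continuous on $\R^3$ and $C^1$ up to $\Gamma$ from both sides. The interior and exterior normal derivatives are $\partial_n^\mp u=(\pm\frac12+D_k')\phi$. With $\psi$ from Lemma~\ref{lem:psi} put
\[V:=2\Re\big((\nabla\psi\cdot\nabla\bar u)\nabla u\big)+\big(k^2|u|^2-|\nabla u|^2\big)\nabla\psi+\Delta\psi\,\Re(\bar u\nabla u).\]
Off $\Gamma$, the equation $\Delta u=-k^2u$ and the convexity of $\psi$ give
\begin{equation}\label{eq:mor}
\Div V=2\,\nabla\bar u\cdot(\nabla^2\psi)\nabla u+\nabla\Delta\psi\cdot\Re(\bar u\nabla u)\ge-C\eps^{-1}\jx^{-2}|u|\,|\nabla u| .
\end{equation}
Since $\nabla\psi=n$ on $\Gamma$, the tangential derivatives drop out of the jump of $V\cdot n$:
\[(V^--V^+)\cdot n=|\partial_n^-u|^2-|\partial_n^+u|^2+\Delta\psi\,\Re(\bar u\phi)=2\Re(\bar\phi\,D_k'\phi)+\Delta\psi\,\Re(\bar\phi\,S_k\phi).\]
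For fixed $k$, $u=O(|x|^{-1})$ and $\nabla u=iku\,\hat x+O(|x|^{-2})$ at infinity. Hence $V\cdot\hat x=2k^2|u|^2\,\hat x\cdot\nabla\psi+O(|x|^{-3})$. By Green's formula, $k\int_{|x|=R}|u|^2\to\Im(S_k\phi,\phi)$ as $R\to\infty$; in particular this limit is nonnegative.

Integrate \eqref{eq:mor} over $\{|x|<R\}\setminus\Gamma$ and let $R\to\infty$. Lemma~\ref{lem:pot} and \eqref{eq:GS} yield
\[\Re(D_k'\phi,\phi)+\Lambda k\Im(S_k\phi,\phi)\ge-C\eps^{-1}\sigma_k\|\phi\|^2 .\]
As $\eta\ge k\ge\Lambda k-\eps^2k$, it follows that
\[\Re(\Ak\phi,\phi)=\tfrac12\|\phi\|^2+\Re(D_k'\phi,\phi)+\eta\Im(S_k\phi,\phi)\ge\Big(\tfrac12-C(\eps^{-1}+\eps^2k)\sigma_k\Big)\|\phi\|^2 .\]
The choice $\eps:=\frac12k^{-1/3}$ gives the stated inequality. Finally $\gamma\le\frac12$, because $\Ak-\frac12I$ is compact on a $C^3$ surface.
\end{proof}

\subsection{Slender pyramids}
In contrast to the plane, convexity alone is not sufficient in $\R^3$. As in \cite{CS}, the obstruction comes from the static operator near a vertex.
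\begin{theorem}\label{thm:pyr}
Let $P\subset\R^2$ be an open convex polygon containing $0$, and let
\[\Om_L:=\big\{\big((1+x_3/L)x',\,x_3\big):x'\in P,\ |x_3|<L\big\}.\]
There is $L_0$ such that for $L\ge L_0$ the convex pyramid $\Om_L$ has $\gamma(k,\eta)=0$ for all $k>0$ and $\eta\in\R$.
\end{theorem}
\begin{proof}
On a convex surface let $T$ be the operator with kernel $n(x)\cdot(x-y)/(4\pi|x-y|^3)$. On $\partial P$ let $T_P$ be the operator with kernel $n(x)\cdot(x-y)/(2\pi|x-y|^2)$. Both kernels are nonnegative.

\emph{Step 1: the cross-section.} Gauss's formula gives $T_P^*1=\frac12$, so $(T_P1,1)=\frac12\|1\|^2$. Suppose that $(T_Pf,f)\le\frac12\|f\|^2$ for all real $f$. Then the constant $1$ is a maximiser, so $(T_P+T_P^*)1=1$ and $T_P1=\frac12$. But at distance $s$ from a vertex,
\[T_P1\ge c\int_0^c\frac{t\,dt}{(s+t)^2}\longrightarrow\infty\qquad(s\to0),\]
a contradiction. So there is $f$ with $(T_Pf,f)>\frac12\|f\|^2$. Replacing $f$ by $|f|$, we may assume $f\ge0$.

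\emph{Step 2: the cylinder and the pyramid.} On $\partial P\times\R$ let $\phi:=f(x')\mathbf 1_{\{|x_3|<H\}}$. As $H\uparrow\infty$,
\[\int_{-2H}^{2H}\frac{1-|t|/(2H)}{4\pi(r^2+t^2)^{3/2}}\,dt\ \uparrow\ \frac1{2\pi r^2}\qquad(r>0),\]
so $(T\phi,\phi)/(2H)\to(T_Pf,f)$ by monotone convergence. Fix $H$ such that $(T\phi,\phi)>\frac12\|\phi\|^2$. For $L>H$, transplant $\phi$ to the lateral surface of $\Om_L$ by the map $(x',x_3)\mapsto((1+x_3/L)x',x_3)$. As $L\to\infty$, the points, normals and surface elements converge uniformly on the support of $\phi$. By Fatou's lemma the strict inequality persists on $\partial\Om_L$ for all $L\ge L_0$.

\emph{Step 3: concentration at the apex.} A nonzero $\phi_1\ge0$ supported in one lateral face has $(T\phi_1,\phi_1)=0$. So some convex combination $\phi_*\ne0$ of $\phi$ and $\phi_1$ satisfies $((\frac12I-T)\phi_*,\phi_*)=0$. Contract $\phi_*$ towards the apex, keeping its $L^2$ norm fixed. The last equality is preserved, and the contracted functions converge weakly to $0$. The operator $\Ak-(\frac12I-T)$ has a weakly singular kernel and is compact. Hence the quadratic form of $\Ak$ tends to $0$ along these functions.
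\end{proof}

\section{Application: Galerkin methods with arbitrary trial spaces}\label{sec:app}
\begin{corollary}\label{cor:gal}
Let $\Om\subset\R^2$ be a bounded convex domain. There are $k_0,C>0$ with the following property. Let $k\ge k_0$, let $A'_{k,k}\phi=f$, and let $X\subset L^2(\Gamma)$ be any closed subspace. Then exactly one $\phi_X\in X$ satisfies $(A'_{k,k}\phi_X,\chi)=(f,\chi)$ for all $\chi\in X$, and
\[\|\phi_X\|\le\frac2\gess\|f\|,\qquad\|\phi-\phi_X\|\le Ck^{1/2}\inf_{\chi\in X}\|\phi-\chi\| .\]
For a polygon one can take $k_0=2C_\Om/\gess$.
\end{corollary}
\begin{proof}
By Theorem~\ref{thm:main} or Theorem~\ref{thm:poly}, $\gamma(k,k)\ge\gess/2$ for $k\ge k_0$. On every planar Lipschitz boundary, $\|A'_{k,k}\|\le Ck^{1/2}$ for $k\ge k_0$ \cite{CGLL}. The claims follow from the lemmas of Lax--Milgram and C\'ea.
\end{proof}
In particular, the oscillatory trial spaces for convex polygons in \cite{CL,HLM} can be used with the standard operator, with a quasi-optimality constant explicit in $k$ and with no lower bound on their dimension.

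\section{Conclusions}
On a planar convex obstacle, the propagating waves contribute to $\Re(\Ak\phi,\phi)$ with a favourable sign as soon as $\eta\ge k$. At high frequency the evanescent waves matter only at the corners, and there they cost no more than in the static problem. This gives uniform coercivity on every such obstacle, with a limiting constant that depends only on the smallest angle.

In three dimensions the conjecture holds for convex $C^3$ obstacles and fails for slender convex pyramids. We do not determine which convex polyhedra have a uniformly coercive operator; in particular, we make no claim for the cube.

\appendix
\section{Proof of the corner bound}\label{app:lit}
We give the usual concentration argument, in a form that allows curved sides.
\begin{proof}[Proof of Lemma~\ref{lem:upper}]
Fix $k$ and $\eta$. Let $p\in\Gamma$ have opening $\omega_*$, and put $\alpha:=\omega_*/2$. For real $g\in C_c(0,\infty)$ with $\|g\|^2=\frac12$ let
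\[\phi_\delta(x):=\delta^{-1/2}g\big(\ell(x,p)/\delta\big).\]
For small $\delta$ we have $\|\phi_\delta\|=1$, and $\phi_\delta\to0$ weakly as $\delta\to0$. Since $S_k$ is compact, $(S_k\phi_\delta,\phi_\delta)\to0$.

\emph{Points on the same arc.} The function $\phi_\delta$ is supported in two open arcs $I_\delta^\pm$ of length $O(\delta)$ with end point $p$. These decrease to the empty set, so $\nu(I_\delta^\pm)\to0$. By \eqref{eq:abs} and Lemma~\ref{lem:turn}, the pairs $x,y$ in the same arc contribute $o(1)$ to $(D_k'\phi_\delta,\phi_\delta)$.

\emph{Points on different arcs.} Let $x\in I_\delta^+$ and $y\in I_\delta^-$ be at arclength $\delta s$ and $\delta t$ from $p$. The pairs $(x,y)$ and $(y,x)$ together contribute $2\delta\,w\cdot\nabla\Phi_k(x-y)\,g(s)g(t)\,ds\,dt$. With the superscript $0$ as in Section~\ref{sec:conv}, and uniformly for $s,t$ in the support of $g$,
\[2\delta\,w\cdot\nabla\Phi_k(x-y)\longrightarrow-\frac{w^0\cdot z^0}{\pi|z^0|^2}=-\kess\,K_{0,\alpha}(s,t).\]

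Hence $(\Ak\phi_\delta,\phi_\delta)\to\frac12-\kess(K_{0,\alpha}g,g)$. By Lemma~\ref{lem:static}, this number is positive, and its infimum over $g$ is $\frac12-\frac12\kess=\gess$.
\end{proof}

\end{document}
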